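# The homotopy type of the symplectic cobordism category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the category of contact manifolds and $2n$-dimensional symplectic cobordisms has classifying space $\Omega^{\infty-1}MTU(n)$, as conjectured by Ayala. The same holds for Liouville cobordisms. Hypersurfaces of contact type cannot be found by transversality, so we create them by surgeries inside Darboux balls. These surgeries come from a filling theorem for exact Hamiltonian structures.

## 1. Introduction

Symplectic geometry leads to several cobordism categories in dimension $2n$. They differ in the structure on a cobordism and in the hypersurfaces along which one may cut:

1. $\mathrm{Cob}^{\mathrm{alm}}_{2n}$: cobordisms with a non-degenerate 2-form.
2. $\mathrm{Cob}^{\mathrm{sym}}_{2n}$: cobordisms with a symplectic form. The objects are arbitrary symplectic germs along closed hypersurfaces.
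3. $\mathrm{Cob}^{\mathrm{str}}_{2n}$: strong symplectic cobordisms. An object is a closed manifold with a contact form. A morphism is a compact symplectic manifold with a primitive near its boundary, which restricts to the given contact forms and whose Liouville field points inward at the source and outward at the target.
4. $\mathrm{Cob}^{\mathrm{ex}}_{2n}$: Liouville cobordisms, where the primitive is defined everywhere.

Each is a topological category, whose $p$-th nerve space classifies smooth bundles of $p$ composable cobordisms.

By Galatius–Madsen–Tillmann–Weiss [GMTW], the first category has classifying space $\Omega^{\infty-1}MTU(n)$, where $MTU(n)$ is the Thom spectrum of the negative of the universal bundle over $BU(n)$. Ayala [Ay] proved the same for the second. He conjectured it for the third [Ay, §1.3 and Conjecture 4], which is the domain of symplectic field theory [EGH]. We prove this conjecture and its exact analogue.

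**Theorem 1.1.** *For every $n\ge2$, the forgetful functors induce weak equivalences*
$$B\mathrm{Cob}^{\mathrm{ex}}_{2n}\to B\mathrm{Cob}^{\mathrm{str}}_{2n}\to B\mathrm{Cob}^{\mathrm{sym}}_{2n}\to B\mathrm{Cob}^{\mathrm{alm}}_{2n}\simeq\Omega^{\infty-1}MTU(n).$$

The categories themselves are very different. For instance, an overtwisted contact manifold receives no morphism from $\emptyset$ in $\mathrm{Cob}^{\mathrm{str}}_{2n}$, but always does in $\mathrm{Cob}^{\mathrm{alm}}_{2n}$. The theorem says that no such rigidity survives once all cobordisms are inverted.

**Corollary 1.2.** *The spaces in Theorem 1.1 are connected, and their fundamental group is the complex bordism group $\Omega^U_{2n}$. Suppose an invariant of strong symplectic cobordisms, with values in an abelian group, is constant in smooth connected families and additive under composition. Then its value on a closed symplectic manifold depends only on the Chern numbers.*

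The proofs in [GMTW] and [Ay] cut a manifold along regular level sets of a function. This is not available in (3) and (4), because a hypersurface usually cannot be perturbed to one of contact type. Our substitute is Theorem 2.4, which creates a hypersurface of contact type by changing the manifold inside finitely many disjoint Darboux balls. It rests on the following result. Call a boundary component of an exact symplectic manifold a *hole* if it is concave, or if it is convex and contactomorphic to the standard sphere.

**Theorem 1.3.** *Let $\Sigma$ be a closed oriented $(2n-1)$-manifold, $n\geq 2$, and let $a$ be a 1-form on $\Sigma$ with $(da)^{n-1}$ nowhere zero. Then there is a compact exact symplectic manifold $(W,\lambda)$ whose oriented boundary consists of $\Sigma$ and holes, such that $\lambda|_\Sigma=a$.*

The closest earlier result is the existence theorem of Eliashberg–Murphy [EMu] for Liouville cobordisms with overtwisted concave end, and we use it in an essential way. That theorem is not parametric, and it needs boundaries which are already of contact type. We apply it to two fixed cobordisms that map to a torus. Passing to large finite covers then gives a plug which fits into an arbitrarily thin collar (Proposition 4.2). This plug is the main new ingredient.

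The device of implanting a cobordism in a Darboux ball also appears in [EMu]. Using plugs to improve a hypersurface is analogous to Honda–Huang's treatment of convex hypersurfaces in contact manifolds [HH], although we do not use their results. The results (H1)–(H6) that we quote from symplectic and contact topology are stated in Appendix A.

## 2. The comparison theorem

We use sheaves on the category of smooth manifolds, with the conventions of [MW, §2] and [GMTW, §2]. Such a sheaf has a representing space, whose homotopy classes of maps are concordance classes of sections.

We use the following *surjectivity criterion* [MW, §2.4]. A map of sheaves $\mathcal F\to\mathcal G$ is a weak equivalence provided that every section of $\mathcal G$ over a manifold $X$, with a given lift near a closed set $A$, is concordant relative to a neighborhood of $A$ to a section for which the lift extends over $X$. It suffices to treat the case where $X\setminus A$ is relatively compact, since these pairs detect homotopy groups.

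Let $E\to X$ be a submersion with $2n$-dimensional fibers. A *cut* is a closed subset $L\subset E$ which is a codimension zero submanifold and whose *wall* $\partial L$ maps to $X$ by a proper submersion. We think of $L$ as the part of $E$ to the left of the wall. We write $L\le L'$ if $L\subset L'$ and $L'\setminus\operatorname{int}L$ is proper over $X$.

We consider six kinds $\mathfrak g$ of structure. All forms are fiberwise, and $Z$ denotes the Liouville field, defined by $\iota_Z\omega=\lambda$.

| $\mathfrak g$ | structure on $E$ | a cut $L$ is *admissible* if |
|---|---|---|
| $\mathrm{ex}$ | $\lambda$, with $\omega=d\lambda$ symplectic | $Z$ points out of $L$ along $\partial L$ |
| $\mathrm{str}$ | $\omega$ symplectic, $\lambda$ any 1-form | $\omega=d\lambda$ near $\partial L$, and $Z$ points out of $L$ |
| $\mathrm{ex}'$ | as for $\mathrm{ex}$ | always |
| $\mathrm{str}'$ | as for $\mathrm{str}$ | $\omega=d\lambda$ near $\partial L$ |
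| $\mathrm{sym}$ | $\omega$ symplectic | always |
| $\mathrm{alm}$ | $\omega$ non-degenerate | always |

A wall, or a part of one, satisfying the condition in the second row is called *convex*.

**Definition 2.1.** $\mathcal P_{\mathfrak g}$ is the sheaf of posets whose sections over $X$ are pairs $(E,L)$, where $E\to X$ has a $\mathfrak g$-structure and $L$ is an admissible cut. We set $(E,L)\le(E',L')$ if $E=E'$ with the same structure and $L\le L'$.

Let $N^<_p\mathcal P_{\mathfrak g}\subset N_p\mathcal P_{\mathfrak g}$ consist of the chains $L_0\le\dots\le L_p$ with pairwise disjoint walls. Let $\mathcal W_{\mathfrak g,p}$ be the sheaf of germs of such chains along the bundle of compact manifolds $W=L_p\setminus\operatorname{int}L_0$. For $p=0$, $W$ is the wall.

**Lemma 2.2.** *The semi-simplicial maps $N_\bullet\mathcal P_{\mathfrak g}\leftarrow N^<_\bullet\mathcal P_{\mathfrak g}\to\mathcal W_{\mathfrak g,\bullet}$ are level-wise weak equivalences.*

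*Proof.* We apply the surjectivity criterion. Where two nested walls touch, they have the same co-oriented tangent hyperplane. So there is a vertical vector field positively transverse to all walls of a chain. Flow $L_i$ for time $i\varepsilon(x)$, where $\varepsilon\ge0$ is small, vanishes near $A$, and is positive wherever two walls meet. This separates the walls and keeps them admissible.

For the second map, suppose we are given a germ over $X$ and a representative $E$ near $A$. Represent the germ by $W$ with thin open collars attached, so that near $A$ it is an open subset of $E$. Its union with the restriction of $E$ to a smaller neighborhood of $A$ is the required lift. $\square$

For $\mathfrak g=\mathrm{ex}$ or $\mathrm{str}$, the germ beyond $\partial W$ is canonically a symplectization. For $\mathrm{str}$, the extension of $\lambda$ away from the walls is a convex choice. So in each of the four cases of the introduction, $\mathcal W_{\mathfrak g,\bullet}$ models the nerve of $\mathrm{Cob}^{\mathfrak g}_{2n}$, and
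$$B\mathcal P_{\mathfrak g}\simeq B\mathrm{Cob}^{\mathfrak g}_{2n}.$$

A non-degenerate 2-form is a reduction of the structure group to $Sp(2n,\mathbb R)\simeq U(n)$. Collars and embeddings into $\mathbb R^\infty$ are contractible choices. Hence $\mathcal W_{\mathrm{alm},\bullet}$ is level-wise equivalent to the nerve of the category of [GMTW] for the tangential structure $BU(n)\to BO(2n)$. By [GMTW, §5], the Pontryagin–Thom construction gives $B\mathcal P_{\mathrm{alm}}\simeq\Omega^{\infty-1}MTU(n)$. Theorem 1.1 therefore follows from:

**Theorem 2.3 (Comparison theorem).** *For each of the six kinds $\mathfrak g$, the map $B\mathcal P_{\mathfrak g}\to B\mathcal P_{\mathrm{alm}}$ is a weak equivalence.*

*Proof of Corollary 1.2.* The cofiber sequences $\Sigma^{-2}MTU(m-1)\to MTU(m)\to\Sigma^\infty BU(m)_+$ show that $\pi_iMTU(n)=\Omega^U_{2n+i}$ for $i\le0$. This gives the first claim, as $\Omega^U_{2n-1}=0$.

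An invariant as in the statement is a 1-cocycle on $\pi_0$ of the nerve. It therefore defines a homomorphism on the fundamental group. A closed symplectic manifold is a loop at $\emptyset$, and the Pontryagin–Thom construction sends this loop to its complex bordism class. That class is determined by the Chern numbers. $\square$

The geometric input for Theorem 2.3 involves no parameters. It is proved in section 4.

**Theorem 2.4 (Creation of walls).** *Let $M$ be a closed $(2n-1)$-manifold, and let $\lambda$ be a 1-form on $N=M\times[-1,1]$ with $d\lambda$ symplectic. Then the following data exist.*

1. *A finite disjoint union $B\subset\operatorname{int}N$ of closed balls, and a function $f$ supported in $\operatorname{int}N$, such that $(B,\lambda+df)$ is a Liouville domain.*
2. *A Liouville domain $F$, and a Liouville cobordism $G$ whose convex boundary, with its contact form, is $\partial B\sqcup\partial F$. We write $(N',\lambda')$ for the result of gluing $G$ to $(N\setminus\operatorname{int}B,\lambda+df)$.*
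3. *A function $f'$ supported in $\operatorname{int}N'$, and a compact domain $H\subset N'$, such that the Liouville field of $\lambda'+df'$ points out of $H$ along its frontier in $N'$. The domain $H$ is a neighborhood of $M\times\{-1\}\cup\partial_-G$ and is disjoint from $M\times\{1\}\cup\partial F$.*

## 3. Proof of the comparison theorem

### 3.1. Cocycles

By [MW, §4.1] (see also [GMTW, §2.4]), $B\mathcal P_{\mathfrak g}$ is naturally equivalent to the representing space of the sheaf of *cocycles*. A cocycle over $X$ consists of:

- a submersion $E\to X$ with $\mathfrak g$-structure;
- a locally finite open cover $(U_j)$ of $X$, indexed by a fixed uncountable set;
- for each finite non-empty set $I$ of indices, an admissible cut $L_I$ over $U_I=\bigcap_{j\in I}U_j$, such that $L_{I'}\le L_I$ over $U_{I'}$ whenever $I\subset I'$.

We call the sets $L_I\setminus\operatorname{int}L_{I'}$ the *pieces* of the cocycle. The walls are among them. The following operations preserve the concordance class, relative to any open subset of $X$ over which they change nothing.

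**(M1)** Shrink the $U_j$ to open sets $U_j'$, possibly empty, which still cover $X$. The concordance uses the sets $U_j\times(-\infty,0)\cup U'_j\times\mathbb R$.

**(M2)** Replace $E$ by an open subset $E_0$ containing all pieces. The concordance has total space $E\times(-\infty,0)\cup E_0\times\mathbb R$.

**(M3)** Deform the structure through $\mathfrak g$-structures, keeping it fixed near the walls.

**(M4)** Let $V\subset X$ be open and $C\subset V$ compact. Suppose we have admissible cuts $L_I^\sharp$ over $U_I\cap V$, with $L^\sharp_{I'}\le L^\sharp_I$ for $I\subset I'$. Suppose also that either $L_I\le L_I^\sharp$ for all $I$, or $L_I^\sharp\le L_I$ for all $I$. Then we may pass to a cocycle all of whose cuts are restrictions of some $L_I$ or $L_I^\sharp$, and in which only the $L_I^\sharp$ occur over $C$.

To carry out (M4), replace $U_j$ by $U_j\setminus C$ and add a new index $j^\sharp$ with open set $U_j\cap V$. Consider a set of old and new indices, and let $I$ be the set of underlying old indices. In the first case, assign it $L_I^\sharp$ if all its members are new. In the second case, assign it $L_I^\sharp$ if some member is new. Otherwise assign it $L_I$. This is a cocycle. The same recipe, applied to $C\times[1,\infty)\subset V\times(0,\infty)$, gives the concordance.

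### 3.2. Walls without convexity

**Proposition 3.1.** *Theorem 2.3 holds for $\mathfrak g=\mathrm{ex}'$, $\mathrm{str}'$ and $\mathrm{sym}$.*

The cases $\mathrm{ex}'$ and $\mathrm{sym}$ are instances of the main theorem of [Ay]. We give a proof that covers all three. As in [GMTW, §6], we first remove closed components by puncturing them.

*Proof.* Let $\mathcal P^\circ_{\mathfrak g}\subset\mathcal P_{\mathfrak g}$ be the subsheaf on which no fiber of $E$ has a compact component.

*Step 1. The map $B\mathcal P^\circ_{\mathfrak g}\to B\mathcal P_{\mathfrak g}$ is an equivalence for these three $\mathfrak g$ and for $\mathrm{alm}$.*

For $\mathrm{ex}'$ the two sheaves are equal. In the other cases, take a cocycle which lies in $\mathcal P^\circ_{\mathfrak g}$ over an open set $O\supset A$. Choose an open set $O_0\supset A$ with $\overline O_0\subset O$, and an open cover $(U_j')$ with $\overline{U_j'}\subset U_j$.

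Let $K\subset E$ be the union of all pieces $L_I\setminus\operatorname{int}L_{I'}$, each restricted to $\bigcap_{j\in I'}\overline{U'_j}$. Let $K_0\subset K$ be the corresponding union of walls. Both sets are closed and proper over $X$, and $K_0$ is nowhere dense in each fiber. Choose an open neighborhood $E'$ of $K$ whose closure is proper over $X$. By (M1), replace $U_j$ by $U_j'\cup(U_j\cap O_0)$.

A submersion is a product near any compact subset of a fiber. So each $x\in X\setminus O$ has a compact neighborhood $C\subset X\setminus\overline O_0$ with finitely many disjoint fiberwise embeddings
$$C\times D^{2n}\to E\setminus K_0$$
having the following property: every compact component of a fiber over $C$ which lies in $E'$ contains one of these discs. We may assume that each embedding lands in $E'$ or in $E\setminus K$. Finitely many such sets $C$ cover the compact set $X\setminus O$.

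We replace these families of discs, one at a time, by pairwise disjoint sections over compact sets. Near each point of $C$, some constant section of $C\times D^{2n}$ misses the sections already chosen. Take finitely many of these whose domains cover $C$, and perturb the constants so that they are distinct. Once all sections are chosen, thicken them to pairwise disjoint families of small balls over slightly larger open sets.

For each family of balls $B$ lying in $E'$, apply (M4) with $L^\sharp=L\cup B$. In the case $\mathrm{str}'$, first use (M3) to make $\lambda$ a primitive of $\omega$ near $B$. After this, none of the sections meets a piece. By (M2) we may delete them all, and then restrict to $E'\cup E|_{O_0}$.

A compact component of a fiber of the result would be a compact component of an original fiber over $X\setminus O$. It would lie in $E'$ and miss all the sections. There is no such component.

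*Step 2. The map $N_p\mathcal P^\circ_{\mathfrak g}\to N_p\mathcal P^\circ_{\mathrm{alm}}$ is an equivalence.*

By the proof of Lemma 2.2, it suffices to consider a bundle of manifolds without compact components, carrying a non-degenerate form $\sigma$ which near $A$ comes from a $\mathfrak g$-structure $(\omega,\lambda)$. For $\mathrm{sym}$, put $\lambda=0$.

Let $\eta=\rho\cdot(\omega-d\lambda)$, where $\rho$ is a cut-off function on $X$ equal to $1$ near $A$. This form is fiberwise closed. It is zero for $\mathrm{ex}'$, and it vanishes near the walls for $\mathrm{str}'$. Apply (H1) over the simplices of a triangulation of $X$. This deforms $\sigma$, relative to a neighborhood of $A$, to a symplectic form $\eta+d\tilde\lambda$, where $\tilde\lambda=\lambda$ near $A$. This is the required lift. $\square$

### 3.3. Convex walls

**Proposition 3.2.** *The maps $B\mathcal P_{\mathrm{ex}}\to B\mathcal P_{\mathrm{ex}'}$ and $B\mathcal P_{\mathrm{str}}\to B\mathcal P_{\mathrm{str}'}$ are weak equivalences.*

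Together with Proposition 3.1, this proves Theorem 2.3.

*Proof.* Take a cocycle for $\mathrm{ex}'$ or $\mathrm{str}'$ whose walls are convex over an open set $O\supset A$. We must make all walls convex by a concordance relative to a neighborhood of $A$.

*Step 1. Disjoint slabs.* Choose an open cover $(U'_j)$ with $\overline{U_j'}\subset U_j$. Triangulate $X$ so finely that every simplex meeting $\overline{U_j'}$ lies in $U_j$, and no simplex meets both $A$ and $X\setminus O$. Let $\sigma$ range over the finite subcomplex generated by the simplices that meet $X\setminus O$, and put
$$I(\sigma)=\{j:\sigma\cap\overline{U'_j}\ne\emptyset\}.$$

The handles associated with the triangulation, slightly enlarged, give compact sets $C_\sigma$ whose interiors cover this subcomplex. Two of them meet only if one simplex is a face of the other. We may take $C_\sigma$ so close to $\sigma$ that it lies in $U_{I(\sigma)}\setminus A$ and misses $\overline{U'_j}$ for all $j\notin I(\sigma)$.

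Over a neighborhood of $C_\sigma$, choose a *slab*
$$N_\sigma\cong\partial L_{I(\sigma)}\times[-1,1].$$
By this we mean a closed sub-collar of an inner collar of $L_{I(\sigma)}$, which misses the wall and on which $\omega=d\lambda$. If $\sigma\subset\tau$, then $L_{I(\tau)}\le L_{I(\sigma)}$. We choose the slabs in order of decreasing dimension, each sufficiently close to its wall. Then $N_\tau$ lies strictly to the left of $N_\sigma$ for $\sigma\subsetneq\tau$. In particular, the slabs are pairwise disjoint.

*Step 2. Small parameter sets.* The conclusion of Theorem 2.4 is stable under perturbation. Indeed, suppose $\lambda_x$ is $C^1$-close to $\lambda$. Keep $B,F,G,H,f,f'$, and add to $\lambda'$ the form $\lambda_x-\lambda$, cut off in a collar of $\partial B$ in $G$. All the required conditions are open.

Let $d=\dim X$, and choose $d+1$ disjoint sub-slabs in each $N_\sigma$. For each $x\in C_\sigma$, apply Theorem 2.4 to the fiber over $x$ of each sub-slab. In a local trivialization, the resulting data remain valid over a neighborhood of $x$.

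Cover $C_\sigma$ by the interiors of finitely many compact sets $C_\nu$, each having an open neighborhood $V_\nu$ that is relatively compact in one of these neighborhoods. Since $X$ has dimension $d$, we can arrange that the $V_\nu$ fall into $d+1$ classes, each consisting of sets with disjoint closures. Use a different sub-slab for each class.

Doing this for all $\sigma$ gives finitely many pairwise disjoint slabs
$$N_\nu=V_\nu\times M_\nu\times[-1,1]\subset E,$$
each carrying the data of Theorem 2.4. Let $L_\nu$ be the cut with wall $V_\nu\times M_\nu\times\{1\}$, obtained from $L_{I(\sigma)}$ by removing a collar.

We now apply (M1) three times.

- Replace $U_j$ by $U_j'\cup(U_j\cap O_0)$, where $O_0\subset O$ is a neighborhood of $A$ missing all $V_\nu$.
- Add the indices $\nu$, with open sets $\operatorname{int}C_\nu$. To a set of indices containing new ones, assign the smallest of the corresponding cuts $L_\nu$. This defines a cocycle, because the $L_\nu$ are linearly ordered on overlaps and lie to the left of all old cuts.
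- Intersect the old open sets with $O$.

The only walls which may now fail to be convex are those of the $L_\nu$, and these occur only over $C_\nu$.

*Step 3. Surgery.* We treat one $\nu$ at a time and drop it from the notation. Over $V$ there are three types of cuts:

- *left* cuts miss the slab $N$;
- *right* cuts contain a neighborhood of $N$;
- *middle* cuts contain $N$ and have $M\times\{1\}$ as part of their wall.

A modified cut keeps the type of the cut it came from. We perform six operations. Each takes place over a neighborhood of $C$ on which the previous one has taken full effect.

1. By (M3), replace $\lambda$ by $\lambda+df$ on $N$. By (M2), add to $E$ a disjoint copy of $F$ with an open outer collar, lying in no cut.
2. By (M4), replace every cut $L$ by $L\cup B\cup F$. The new parts of the walls are $\partial B$ and $\partial F$, which are convex.
3. The interior of $B\sqcup F$ now meets no piece. Over a compact neighborhood of $C$, delete it by (M2), except for a thin collar of the boundary. Over the interior of that neighborhood, glue in $G$ with an open collar beyond $\partial_-G$, and add all new points to every cut. This is (M2) in reverse. The slab has been replaced by $N'$.
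4. By (M4), remove $G\setminus\partial_-G$ from every left cut, leaving the other cuts unchanged. This respects the order, because any cut below a left cut is a left cut. The new part $\partial_-G$ of the wall is convex, because $Z$ points into $G$ there.
5. No wall now meets $\operatorname{int}N'$. By (M3), replace $\lambda'$ by $\lambda'+df'$.
6. By (M4), replace every middle cut $L$ by $(L\setminus N')\cup H$, leaving the other cuts unchanged. This respects the order, because left cuts meet $N'$ only in $\partial_-G\subset H$, and right cuts contain $N'$.

Middle cuts occur only over $C$. So after the last operation, $M\times\{1\}$ is no longer part of any wall, and all parts of walls that we have added are convex. The other slabs, and the types of cuts relative to them, have not changed. Once every $\nu$ has been treated, all walls are convex. $\square$

## 4. Fillings of Hamiltonian structures

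Put $k=n-1$. We orient symplectic manifolds by $\omega^n$, and boundaries by the outward normal. A boundary component of $(W,\lambda)$ is then convex or concave according as $\lambda$ restricts to a positive or a negative contact form.

Let $\Sigma$ be a closed oriented $(2n-1)$-manifold. A 1-form $a$ on $\Sigma$ is *Hamiltonian* if $(da)^k$ is nowhere zero. A 1-form $\theta$ is *positive* for $a$ if $\theta\wedge(da)^k>0$. Equivalently, $\theta(R)>0$, where $R$ is a suitably directed vector field spanning $\ker da$.

For positive $\theta$ and small $\varepsilon$, the form $d(a+u\theta)$ is symplectic on $\Sigma\times(-\varepsilon,\varepsilon)$, where $u$ is the second coordinate. By the coisotropic neighborhood theorem, this is a model for a neighborhood of any oriented hypersurface on which a primitive restricts to $a$. The given primitive differs from $a+u\theta$ by an exact form. Consequently, exact symplectic manifolds can be glued along oppositely oriented boundary components on which the primitives agree up to an exact form.

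**Definition 4.1.** For Hamiltonian forms $a,a'$ on $\Sigma$, write $a\prec a'$ if there is a compact exact symplectic manifold $(W,\lambda)$ whose oriented boundary consists of $-\Sigma$, $\Sigma$ and holes, such that $\lambda$ restricts to $a$ on $-\Sigma$ and to $a'$ on $\Sigma$.

The relation $\prec$ is transitive, and it is unaffected by adding exact forms to $a$ or $a'$. It is also $C^1$-open in $(a,a')$, since a small change of the boundary values extends to a small change of $\lambda$. We will show that it is reflexive.

Let $\mathbb T=\mathbb R^k/\mathbb Z^k$. On $P=\mathbb T\times\mathbb R^k\times\mathbb R^2$ use coordinates $(q,p,z,u)$, and put
$$\mu=p\,dq+u\,dz,\qquad P_\varepsilon=\{|p|\le1,\ |z|\le1,\ |u|\le\varepsilon\}.$$
The following is proved in section 5.

**Proposition 4.2 (The plug).** *There is $\delta\in(0,1)$ with the following property. Let $\varepsilon>0$ and $v\in\mathbb R^k$. Let $\varphi(p,z)\ge0$ be smooth and compactly supported in $\{|p|<\delta,\ |z|<\delta\}$, with $p\cdot\partial_p\varphi\le0$. Equip $P\setminus P_\varepsilon$ with the form*
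$$\begin{cases}\mu+v\,dq-\varphi\,dz,&u>0,\\ \mu+v\,dq,&u\le0.\end{cases}$$
*Then $P\setminus P_\varepsilon$, with this primitive, is the complement of a compact set in an exact symplectic manifold whose boundary consists of holes.*

It is essential that $\varepsilon$ can be taken small while $\varphi$ is kept fixed. To place the plugs we need two standard facts about flows.

**Lemma 4.3.** *Let $a$ be Hamiltonian.*

1. *Let $K$ be either $\mathbb T\times\{|p|\le2\}$ or a closed round ball in $\mathbb R^{2k}$, with its standard symplectic form $\omega_K$. Let $K^\circ\subset\operatorname{int}K$ be open and non-empty. Then there are finitely many disjoint boxes $Q_i\cong K\times[-2,2]$ in $\Sigma$ such that every orbit of $R$ meets one of the sets $K^\circ\times\{0\}$. On $Q_i$ we have $da=c_i\omega_K$ for a constant $c_i>0$, and $dz(R)>0$ for the last coordinate $z$.*
2. *Suppose $\psi\ge0$ is smooth and every orbit meets $\{\psi>0\}$. Then $\psi+dg(R)>0$ for some function $g$.*

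*Proof.* (1) A rescaled copy of $K$ embeds in any Darboux ball so that a prescribed point lies in $K^\circ$. For the first choice of $K$, use a neighborhood of a small product torus.

Choose finitely many compact transverse discs which together meet all orbits, and treat them in turn. For a point $y$ of the current disc, a short orbit segment through $y$ meets the transverse copies of $K$ already chosen in a finite set. So a small copy of $K$ around $y$, in a slight extension of the disc, misses them after being flowed for any time in some open interval. Cover the disc by finitely many of the resulting sets $K^\circ$, and flow these copies for distinct times. At the end, thicken all copies along the flow.

(2) Let $\Phi_t$ be the flow of $R$. By compactness, the average of $\psi\circ\Phi_t$ over $t\in[-T,T]$ is everywhere positive for large $T$. It has the required form, because $\psi\circ\Phi_t-\psi=R\big(\int_0^t\psi\circ\Phi_s\,ds\big)$. $\square$

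**Proposition 4.4.** *Every Hamiltonian form satisfies $a\prec a$.*

*Proof.* Apply Lemma 4.3(1) with $K=\mathbb T\times\{|p|\le2\}$ and $K^\circ=\{|p|<\delta/2\}$. Fix $\varphi$ as in Proposition 4.2, positive on $K^\circ\times\{0\}$. Let $b$ be the 1-form equal to $c_i\varphi\,dz$ on $Q_i$ and zero elsewhere.

By Lemma 4.3(2), some form $\theta'=b+dg$ is positive. Fix $t>0$ so small that $d(a+u\theta')$ is symplectic on $\Sigma\times[-t,0]$. This collar shows that
$$a-tb\prec a.\tag{4.1}$$

Next choose a positive form $\theta$ equal to $c_i\,dz$ on each $Q_i$. For small $\varepsilon$, consider $\Sigma\times[0,4\varepsilon]$ with the primitive $a+u\theta$. Over $Q_i$, use $u-2\varepsilon$ as the last coordinate. The primitive is then $c_i(\mu+v_i\,dq)$ plus an exact form, for some $v_i\in\mathbb R^k$.

Replace $P_\varepsilon$ by the plug for $(\varepsilon,v_i,t\varphi)$, scaled by $c_i$, and change the primitive above it as in Proposition 4.2. Extend the exact term over the plug so that it vanishes near the holes. The form on the bottom boundary is still $a$, while the form on the top boundary becomes $a+4\varepsilon\theta-tb$. Thus
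$$a\prec a+4\varepsilon\theta-tb$$
for all small $\varepsilon$. By (4.1) and openness, $a+4\varepsilon\theta-tb\prec a$ for small $\varepsilon$. Transitivity gives $a\prec a$. $\square$

*Proof of Theorem 1.3.* By Proposition 4.4 and openness, every Hamiltonian form has a neighborhood in which any two forms satisfy $a'\prec a''$. By compactness and transitivity, $a_0\prec a_1$ for every path $a_s$ of Hamiltonian forms.

By (H3), there is a positive contact form $\alpha$ on $\Sigma$ such that $d\alpha$ is homotopic to $da$ through 2-forms of maximal rank. By (H2), $\alpha$ and $a$ are joined by a path of Hamiltonian forms. Hence $\alpha\prec a$. In the resulting cobordism, the boundary $(-\Sigma,\alpha)$ is concave, so its components are holes. $\square$

*Proof of Theorem 2.4.* Orient $M=M\times\{0\}$ as boundary of $M\times[-1,0]$, and put $a=\lambda|_M$.

*Step 1. Contact type outside boxes.* Apply Lemma 4.3(1) with $K$ a ball and $K^\circ$ a smaller concentric open ball. Let $Q$ be a union of slightly smaller boxes, one in the interior of each $Q_i$. Choose $\psi\ge0$ supported in $\operatorname{int}Q$ and positive on the sets $K^\circ\times\{0\}$, and take $g$ from Lemma 4.3(2).

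For a large constant $c$, the form $\alpha=a+c\,dg$ satisfies $\alpha(R)>0$ wherever $\psi=0$. So it is a positive contact form near $M\setminus\operatorname{int}Q$. Extend $cg$ to a function $f_1$ supported in $\operatorname{int}N$, and put $\lambda_1=\lambda+df_1$. By (H3), there is a positive contact form $\alpha'$ on $M$ which equals $\alpha$ near $M\setminus\operatorname{int}Q$.

*Step 2. The balls.* In the collar model with $\theta=c_i\,dz$ on $Q_i$, a thin neighborhood of $Q_i$ is a convex subset of $\mathbb R^{2n}$ with a constant symplectic form. Choose in it a smooth convex body containing $Q\cap Q_i$ in its interior. Let $B$ be the union of these disjoint balls. The radial primitive makes each of them a Liouville domain, and it differs from $\lambda$ by an exact form. Cutting off gives the function $f$.

*Step 3. The replacement.* Choose a collar $M\times[-r,r]$, with coordinate $s$, such that $Q\times[-r,r]\subset\operatorname{int}B$ and $\lambda_1=e^s\alpha$ over a neighborhood of $M\setminus\operatorname{int}Q$. Remove from $N$ the two sets
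$$Q\times[-2r/3,-r/3]\quad\text{and}\quad Q\times[r/3,2r/3].$$
On $Q\times(-r/3,r/3)$, replace $\lambda_1$ by $e^s\alpha'$. The result is a smooth primitive of a symplectic form, since $\alpha'=\alpha$ near $\partial Q$.

Enlarge the two removed sets to open sets $O_\pm$ with smooth boundary, whose closures lie in $\operatorname{int}B$ on opposite sides of $M$. The primitive restricts to a Hamiltonian form on $\partial O_\pm$. Fill $\partial O_+$ and $\partial O_-$ separately by Theorem 1.3, and call the result $(N',\lambda_2)$.

The hypersurface $M$ separates $N'$ into a left part $N'_-$ and a right part $N'_+$. The Liouville field of $\lambda_2$ crosses $M$ from left to right.

*Step 4. The remaining data.* Let $G$ be the part of $N'$ that has replaced $B$. Choose a function $f'$ on $N'$ which equals $f_1-f$ near $N\setminus\operatorname{int}B$ and vanishes near the holes. Put $\lambda'=\lambda_2-df'$. Then $\lambda'=\lambda+df$ near $N\setminus\operatorname{int}B$, and $(G,\lambda')$ is a Liouville cobordism.

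Its convex boundary consists of $\partial B$ and standard contact spheres. Every contact form for the standard structure is induced by a star-shaped domain in $\mathbb R^{2n}$. Let $F$ be the disjoint union of these domains.

Finally, let $H$ be obtained from $N'_-$ by removing Liouville collars of its convex holes and adding Liouville collars of the concave holes of $N'_+$. The Liouville field of $\lambda_2=\lambda'+df'$ points out of $H$ along its whole frontier. $\square$

## 5. Construction of the plug

We first put the theorem of Eliashberg–Murphy into the form we need.

**Lemma 5.1.** *Let $(W,\eta)$ be a connected almost symplectic cobordism between contact manifolds, either of which may be empty. Let $D\subset\operatorname{int}W$ be a closed ball. Then $D$ can be replaced by a compact manifold so that the result is a Liouville cobordism with the following properties. It induces the given contact structures on $\partial W$, and its other boundary components are holes. On $W\setminus\operatorname{int}D$, its symplectic form is homotopic to $\eta$ in the sense of (H4).*

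*Proof.* Remove two disjoint open balls $D_\pm$ from $\operatorname{int}D$. Near $\partial D_+$, prescribe a convex contact boundary, standard if $n>2$ and overtwisted if $n=2$. What is left of $D$ deformation retracts onto the union of $\partial D$, $\partial D_+$ and an arc joining them. So the prescribed non-degenerate forms extend over it.

By (H3), we can deform the extension so that $\partial D_-$ is an overtwisted concave boundary. Now apply the first part of (H4). If $n=2$, use the second part to attach to $\partial D_+$ a Liouville cobordism ending at the standard sphere. $\square$

*Proof of Proposition 4.2.* Put $\lambda_0=p\,dq+\frac12(u\,dz-z\,du)$, so that $\mu=\lambda_0+d(uz/2)$. The set
$$\Delta=\{|p|^2+z^2+u^2\le1\}=\mathbb T\times D^{k+2}$$
is a Liouville domain for $\lambda_0$. Its boundary $Y$ contains the Legendrian torus $\Lambda=\{p=0,\ z=0,\ u=1\}$.

*Step 1. Two cobordisms over $\mathbb T$.* Let $S\subset\mathbb R^{k+3}$ be an oriented hypersurface. Identifying $\partial_{q_1}$ with the unit normal of $S$ trivializes the tangent bundle of $\mathbb T\times S$. This gives a $\mathbb T$-invariant non-degenerate 2-form, which we choose compatible with the orientation.

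On a flat part of $S$, identified with a part of $\mathbb R^{k+2}$ by an orientation-preserving isometry, this form has constant coefficients. Linear symplectic forms inducing a given orientation form a connected space. So we can deform our form $\mathbb T$-invariantly until it equals $d\lambda_0$ there. We use two hypersurfaces.

- $S_1$ consists of two parallel flat unit discs joined by a neck near their centers. Then $\mathbb T\times S_1$ is an almost symplectic cobordism with two convex boundary components $Y$ and $Y'$, both copies of $\partial\Delta$.
- $S_2$ is a sphere having a flat part, with an open unit disc removed from the interior of that part. Then $\mathbb T\times S_2$ has one boundary component, a concave copy of $\partial\Delta$.

Let $\Lambda'\subset Y'$ be the copy of $\Lambda$. Choose an arc $\gamma\subset S_1$, radial near its ends, such that $\mathbb T\times\gamma$ joins $\Lambda'$ to $\Lambda$.

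Apply Lemma 5.1 to both manifolds, in the first case with $D$ disjoint from $\mathbb T\times\gamma$. We obtain Liouville cobordisms $G_1$ and $G_2$. Homotope the projections to $\mathbb T$ so that they are constant on $D$. This gives maps $q\colon G_i\to\mathbb T$ which are the projection near the copies of $\partial\Delta$ and are constant near the holes.

*Step 2. A Lagrangian cylinder.* The space of Lagrangian $n$-frames in a symplectic vector space is connected. So the tangent frames at the two ends of $\mathbb T\times\gamma$ extend to a $\mathbb T$-invariant field of Lagrangian frames along it. Carry this field along the homotopy of Lemma 5.1.

At each end, the outward vectors which complete the frame of the Legendrian to a Lagrangian frame form a convex set, and this set contains $Z$. We may therefore assume that near its ends our formal Lagrangian consists of the Liouville cylinders over $\Lambda$ and $\Lambda'$. By (H5), there is a Lagrangian immersion $\mathbb T\times[0,1]\to G_1$ with these ends. After a perturbation, its only singularities are finitely many transverse double points in the interior.

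Around each double point, choose a small Darboux ball in which both branches are linear. Make $q$ constant there, and make the primitive radial by adding an exact form. The two branches meet the boundary sphere in two disjoint parametrized Legendrian spheres. Replace the ball by the cobordism of (H6), and the two Lagrangian discs by the disjoint discs which (H6) provides. This only adds concave holes, near which $q$ is locally constant.

We may thus assume that $G_1$ contains an *embedded* Lagrangian $\mathcal L\cong\mathbb T\times[0,1]$ joining $\Lambda'$ to $\Lambda$.

*Step 3. A tube.* Rescale $G_1$ and add a piece of symplectization, so that its contact form on $Y$ is $\lambda_0|_Y$. Put
$$(\widehat G,\lambda)=G_1\cup_Y(P\setminus\operatorname{int}\Delta,\lambda_0),$$
and extend $\mathcal L$ by $\{p=0,\ z=0,\ u\ge1\}$.

Near $\Lambda'$, the contact form on $Y'$ has the normal form $p'\,dq-dz$. In the Liouville collar we have
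$$\lambda=e^s(p'\,dq-dz)=\mu,\qquad\text{where } p=e^sp',\quad u=-e^s,\quad s\le0.$$
The relative Lagrangian neighborhood theorem now gives $\delta\in(0,1)$ and a symplectic embedding of
$$\Theta=\{|p|<\delta,\ |z|<\delta,\ u\ge-1\}\subset P$$
onto a neighborhood of $\mathcal L$ in $\widehat G$, with these properties:

- it is the identity near $\{u\ge1\}$, and its image meets $P\setminus P_1$ only in the part $\{u>1\}$ of $\Theta$;
- it maps $\{u=-1\}$ into $Y'$, and $\lambda=\mu$ near this face.

This is the $\delta$ of the proposition. Nothing so far depends on $\varepsilon$, $v$ or $\varphi$.

*Step 4. Passing to a cover.* Choose an integer $m\ge1/\varepsilon$. Pull back the covering $m\colon\mathbb T\to\mathbb T$ along $q$, and divide the primitives by $m$. This gives $(\widehat G_m,\lambda_m)$ and $G_{2,m}$, with maps $\tilde q$ to $\mathbb T$ satisfying $m\tilde q=q$. The covering is trivial near each hole, so holes lift to holes, and $\tilde q$ is locally constant near them.

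Over $P\setminus\Delta$ and over $\Theta$, the covering is the standard one in the torus coordinate. There we divide both the torus coordinate and $u$ by $m$, and keep $p$ and $z$. This turns $\lambda_0/m$ into $\lambda_0$, and $\mu/m$ into $\mu$.

In the new coordinates, $\widehat G_m$ contains $(P\setminus P_\varepsilon,\lambda_0)$ with compact complement. It also contains the tube
$$\Theta_m=\{|p|<\delta,\ |z|<\delta,\ u\ge-1/m\},$$
with the same $\delta$ as before. The tube ends on the cover $Y'_m$ of $Y'$, and $\lambda_m=\mu$ near that end.

*Step 5. Changing the form along the tube.* This step is a version of inflation (compare [LM]). Replace $\lambda_m$ by $\lambda_m-\varphi\,dz$ on $\Theta_m$. The differential of the new form is
$$dp\wedge dq+d(u-\varphi)\wedge dz,$$
which is symplectic. For $t\in[0,1]$, the form $\lambda_m-t\varphi\,dz$ restricts on $Y'_m\cap\Theta_m$ to $\alpha_t=p\,dq-(1/m+t\varphi)\,dz$. We compute
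$$\alpha_t\wedge(d\alpha_t)^k=-\Big(\frac1m+t\varphi-t\,p\cdot\partial_p\varphi\Big)\,dz\wedge(dp\wedge dq)^k.$$
The bracket is positive, by the hypotheses on $\varphi$. So $Y'_m$ remains convex, and by Gray's theorem its contact structure changes only by an isotopy.

We may therefore attach to $Y'_m$ a piece of symplectization, followed by a large rescaling of $G_{2,m}$. The boundary of the resulting exact symplectic manifold consists of holes.

The attaching map is isotopic to the identity. So after a homotopy near $Y'_m$, the two maps $\tilde q$ combine to a single smooth map to $\mathbb T$. It is the projection on $P\setminus P_\varepsilon$ and is locally constant near the holes. Add to the primitive the pull-back of $v\,dq$ under this map. Add also the differential of a function which equals $uz/2$ on $P\setminus P_\varepsilon$ and vanishes near the holes. These closed forms change neither the symplectic form nor the holes, and on $P\setminus P_\varepsilon$ the primitive is now the required one. $\square$

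## Appendix A. Quoted results from symplectic and contact topology

Throughout, $n\ge2$.

**(H1)** (Gromov [Gr]; see [EMi, §10.2].) Let $V$ be a manifold without compact components. Let $\sigma_x$ be non-degenerate 2-forms and $\eta_x$ closed 2-forms on $V$, parametrized by a disc. Suppose that $\sigma_x=\eta_x+d\lambda_x$ for $x$ near the boundary of the disc. Then $\lambda_x$ extends over the disc so that the forms $\eta_x+d\lambda_x$ are symplectic, and so that this family is homotopic to $\sigma_x$ through non-degenerate forms, relative to a neighborhood of the boundary.

**(H2)** (McDuff [McD]; see [EMi, §10.4].) On a closed odd-dimensional manifold, two exact 2-forms of maximal rank which are homotopic through 2-forms of maximal rank are homotopic through exact such forms.

**(H3)** (Borman–Eliashberg–Murphy [BEM]; in dimension three, Eliashberg [El].) Let $\sigma$ be a 2-form of maximal rank on a closed oriented $(2n-1)$-manifold. Suppose that near a closed set $A$ we have $\sigma=d\alpha$ for a positive contact form $\alpha$. Then there is a positive contact form $\alpha'$ on the whole manifold, equal to $\alpha$ near $A$, such that $d\alpha'$ is homotopic to $\sigma$ through forms of maximal rank. If $A=\emptyset$, it can be chosen overtwisted.

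**(H4)** An *almost symplectic cobordism* between contact manifolds is a compact cobordism with a non-degenerate 2-form which, near the boundary, is that of a strong symplectic cobordism between them.

(Eliashberg–Murphy [EMu, Theorem 1.1].) Let $(W^{2n},\eta)$ be a connected almost symplectic cobordism between non-empty, possibly disconnected, contact manifolds. Suppose that some concave component is overtwisted. If $n=2$, suppose also that some convex component is overtwisted. Then $W$ has a Liouville cobordism structure $\lambda$ inducing the given contact structures. Moreover, $d\lambda$ is homotopic to $\eta$ through non-degenerate forms which are fixed along $\partial W$ up to a positive factor.

(Etnyre–Honda [EH, Theorem 1.2].) There is a Stein cobordism from any overtwisted contact 3-sphere to the standard one.

**(H5)** (Gromov, Lees; see [Gr] and [EMi, Ch. 16].) Let $(W^{2n},\lambda)$ be exact symplectic. Let $g\colon\mathcal L^n\to W$ be a map covered by a bundle monomorphism $T\mathcal L\to TW$ with Lagrangian image. Suppose that near a closed set $A$, this monomorphism is $dg$ and $g^*\lambda=0$. Then $g$ is homotopic to a Lagrangian immersion, relative to a neighborhood of $A$. This is the relative $h$-principle for Legendrian immersions into $W\times\mathbb R$.

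**(H6)** (Contact $(+1)$-surgery; see [CE, §3, in particular Proposition 3.10].) Given disjoint parametrized Legendrian spheres in a closed contact manifold $Y$, there is a Weinstein cobordism with convex boundary $Y$ in which they are the belt spheres of the handles. In particular, they bound disjoint Lagrangian discs, the co-cores, which are tangent to the Liouville field.
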